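\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\mc}{\mathcal}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hp}{\tfrac{\pi}{2}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}

\title[Generic blowup and continuation]{Generic blowup and continuation in the supercritical heat flow of corotational harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the corotational harmonic map heat flow from $\R^d$ or $\S^d$ into $\S^d$, $3\leq d\leq 6$, for data of arbitrary size. We show that every bounded solution, continued through its singularities in any way, has only isolated singular points and that each of them is of type I and asymptotically self-similar. For generic data the continuation is unique for all time, and every singularity forms along the ground state shrinker and is resolved by one universal expander. On the sphere, an open and dense set of data flows to a constant map after finitely many such events. This proves a conjecture of Biernat and Bizo\'n. We also classify the corotational shrinkers and determine their Morse indices. The proofs use no computer assistance.
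\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $M$ be a Riemannian manifold and let $\S^d\subset\R^{d+1}$ be the unit sphere. The \emph{harmonic map heat flow} for maps $U(\cdot,t):M\to\S^d$ is the equation
\begin{equation}\label{eq:U}
\partial_tU=\Delta_MU+|\nabla U|^2U,
\end{equation}
the negative gradient flow of the Dirichlet energy. Eells and Sampson \cite{EelSam64} introduced it in order to deform a given map into a harmonic one. For spherical targets, solutions may blow up in finite time \cite{CorGhi89,ChaDinYe92}. If $M$ is a closed surface, there is a canonical continuation with finitely many singular points \cite{Str85}. In higher dimensions the problem is supercritical. Global weak solutions still exist \cite{CheStr89}, but they need not be unique \cite{Cor90}, and the general theory only gives partial regularity. One would like to know which singularities occur, which of them occur for typical data, and whether a typical solution is determined by its data after it has blown up.

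We answer these questions for corotational maps. Throughout,
\[ d\in\{3,4,5,6\},\qquad m:=d-1,\qquad M\in\{\R^d,\S^d\}. \]
We use polar coordinates $(r,\omega)\in I\times\S^{d-1}$ on $M$, in which the metric is $\d r^2+a(r)^2\d\omega^2$. Thus $I=(0,\infty)$, $a(r)=r$ on $\R^d$, and $I=(0,\pi)$, $a(r)=\sin r$ on $\S^d$. The finite endpoints of $I$ are called \emph{poles}. For $U=(\omega\sin u,\cos u)$ with $u=u(r,t)$, Eq.~\eqref{eq:U} becomes
\begin{equation}\label{eq:u}
u_t=u_{rr}+m\frac{a'}{a}u_r-\frac{m}{a^2}\sin u\cos u .
\end{equation}
On $\R^d$, the function $f(r/\sqrt{T-t})$ solves Eq.~\eqref{eq:u} if and only if
\begin{equation}\label{eq:f}
\mc Af=\frac{m}{y^2}\sin f\cos f,\qquad \mc A:=\frac1\rho\partial_y\rho\,\partial_y,\qquad \rho(y):=y^me^{-y^2/4}.
\end{equation}
Nonconstant bounded solutions of Eq.~\eqref{eq:f} are called \emph{shrinkers}. Fan \cite{Fan99} constructed infinitely many of them. Our first result gives the complete list and determines their stability.

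\begin{theorem}\label{thm:shr}
For each $n\in\N_0$ there is exactly one bounded solution $f_n\in C^\infty([0,\infty))$ of Eq.~\eqref{eq:f} with $f_n(0)=0$, $f_n'(0)>0$ that takes the value $\frac\pi2$ exactly $n+1$ times. Every nonconstant bounded solution on $(0,\infty)$ equals $k\pi\pm f_n$ for some $k\in\Z$, $n\in\N_0$. On $(0,\infty)$, the function $f_n$ has values in $(0,\pi)$ and exactly $n$ critical points. The Friedrichs realization of $\mc A-my^{-2}\cos(2f_n)$ in $L^2_\rho(0,\infty)$ has discrete spectrum with exactly $n+1$ nonnegative eigenvalues, the smallest of which is $1$.
\end{theorem}

We call $f_0$ the \emph{ground state} and write $b_n:=f_n(\infty)$. To follow the flow through its singularities, we use a notion of solution that imposes no condition at the poles.

\begin{definition}\label{def:sol}
A \emph{solution} is a function $u\in C(I\times[0,\infty))\cap C^\infty(I\times(0,\infty))$ that is bounded on $I\times[0,T]$ for every $T>0$ and satisfies Eq.~\eqref{eq:u} for $t>0$. A pair consisting of a pole and a time $T>0$ is a \emph{regular point} if $U$ extends smoothly to a neighborhood of it in $M\times(0,\infty)$, and a \emph{singular point} otherwise. We denote by $\mc D$ the set of bounded continuous functions on $\overline I$ with values in $\pi\Z$ at the poles, equipped with the uniform distance.
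\end{definition}

\begin{theorem}\label{thm:all}
Let $u_0\in\mc D$. There exists a solution with $u(\cdot,0)=u_0$, and every such solution has the following properties.
\begin{enumerate}
\item[(i)] There are only finitely many singular points in any bounded time interval.
\item[(ii)] If $(0,T)$ is singular, there are $n\in\N_0$, $k\in\Z$, and a sign such that $F:=k\pi\pm f_n$ satisfies
\begin{align}
u(y\sqrt{T-t},t)&\to F(y) &&\text{in $C^\infty_\loc([0,\infty))$ as $t\to T-$},\label{eq:conv}\\
u(r,t)-F\Big(\frac{r}{\sqrt{T-t}}\Big)&\to0 &&\text{as $(r,t)\to(0,T)$, $t\leq T$}.\label{eq:unif}
\end{align}
In particular, $u(r,T)\to k\pi\pm b_n$ as $r\to0$. The blowup is of type I: we have $|\nabla U|^2\leq C(r^2+T-t)^{-1}$ near $(0,T)$ for $t<T$. The same holds at $r=\pi$ if $M=\S^d$.
\item[(iii)] If $M=\S^d$, the total number of singular points is finite and does not exceed the number of sign changes of $\cos u_0$. As $t\to\infty$, $U(\cdot,t)$ converges in $C^\infty(\S^d)$ to a harmonic map.
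\end{enumerate}
\end{theorem}

We call $n$ the \emph{index} of the singular point. Let $\mc G\subset\mc D$ be the set of data that admit a solution all of whose singular points have index $0$ and which, if $M=\S^d$, converges to a constant map. Our main result says that this is the typical behavior and that it determines the flow.

\begin{theorem}\label{thm:gen}
The set $\mc G$ has the following properties.
\begin{enumerate}
\item[(i)] It is open and dense in $\mc D$ if $M=\S^d$, and a dense $G_\delta$ if $M=\R^d$. If $\mc C\subset\mc D$ is totally ordered with respect to the pointwise order, then $\mc C\setminus\mc G$ is at most countable.
\item[(ii)] For $u_0\in\mc G$ there is only one solution with $u(\cdot,0)=u_0$.
\item[(iii)] There is a $g\in C^\infty([0,\infty))$, depending only on $d$, such that $g(0)=\pi$, $g(\infty)=b_0$, $g(r/\sqrt t)$ solves Eq.~\eqref{eq:u} on $\R^d$, and the following holds. If $u_0\in\mc G$ and $(0,T)$ is a singular point with $F=k\pi\pm f_0$, then
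\[ u(r,t)-\Big[k\pi\pm g\Big(\frac{r}{\sqrt{t-T}}\Big)\Big]\to0\qquad\text{as $(r,t)\to(0,T)$, $t>T$}. \]
In particular, $u(0,t)$ jumps from $k\pi$ to $(k\pm1)\pi$. The same holds at $r=\pi$ if $M=\S^d$.
\end{enumerate}
\end{theorem}

We add a few comments.
\begin{itemize}
\item Theorem \ref{thm:gen} proves Conjecture 1 of Biernat and Bizo\'n \cite{BieBiz11} and confirms the global picture that they inferred from numerical experiments on $\S^d$. (Their $f_1$ is our $f_0$.) The degree of $U(\cdot,t)$ on $\S^d$ is $\int_{u(0,t)}^{u(\pi,t)}\sin^m\big/\int_0^\pi\sin^m$, so each generic singular point changes it by $\pm1$. We do not exclude that both poles are singular at the same time.
\item Applying (i) to $\{u_0+\sigma\chi:\sigma\in\R\}$ with a bump function $\chi\geq0$ shows that $\mc G$ is also dense among smooth data in the smooth topology.
\item For smooth data on $\S^d$, our solutions are precisely the corotational weak solutions of Eq.~\eqref{eq:U} in the energy class, see Section \ref{sec:weak}. Thus, regularity and generic uniqueness hold without assuming an energy inequality or a monotonicity formula.
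\item The range of dimensions is optimal, since type II blowup occurs for $d=2$ \cite{RapSch13} and for $d\geq7$ \cite{BieSek19,GhoIbrNgu19}. Uniqueness cannot be expected for all data, because $f_n$ can be continued by many different expanders if $n$ is large \cite{BieBiz11,GerRup11}.
\item All statements, including uniqueness and genericity, refer to the corotational class. We do not obtain rates of convergence.
\end{itemize}

\subsection{Related results}
Biernat, Donninger, and Sch\"orkhuber \cite{BieDonSch17} proved that $f_0$ is nonlinearly stable under small corotational perturbations for $M=\R^3$. They rely on the computer-assisted construction and spectral analysis in \cite{BieDon18}. Angerer, Kistner, and Sch\"orkhuber \cite{AngKisSch26} recently extended this to $d\in\{4,5,6\}$, again with computer assistance, and showed that every shrinker is stable up to some finite codimension. Perturbed target spheres are treated in \cite{Wit26}. These results concern data near a shrinker and end at the blowup time. The eigenvalue count in Theorem \ref{thm:shr} was observed numerically in \cite{BieBiz11}, and the existence of type II blowup for $3\leq d\leq6$ is recorded as an open problem in \cite{BieSek19,GhoIbrNgu19}. For $d\geq7$ there are no shrinkers \cite{BizWas15}.

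Expanders were studied by Germain and Rupflin \cite{GerRup11}. Germain, Ghoul, and Miura \cite{GerGhoMiu17} showed that singular data whose limit at the pole is close to the equator launch more than one solution. They also proved uniqueness among solutions that satisfy the local energy inequality and are assumed to stay in a hemisphere near the singularity.

Several of our arguments have models elsewhere. For $u_t=\Delta u+u^p$, Matano and Merle used intersection numbers with stationary solutions to rule out radial type II blowup below the Joseph--Lundgren exponent \cite{MatMer04}, and they studied generic behavior in \cite{MatMer11}. Continuation and immediate regularization for that equation are the subject of \cite{GalVaz97,FilMatPol05}. The idea that unstable singularities can be perturbed away, in particular by one-sided perturbations, is central in mean curvature flow \cite{ColMin12,ChoChoManSch24}. Our proof of Theorem \ref{thm:shr} is related to Berestycki's uniqueness theorem for nodal solutions of sublinear Sturm--Liouville problems \cite{Ber81}. Maximum principles in a hemisphere and the pendulum picture for corotational harmonic maps go back to J\"ager and Kaul \cite{JagKau79,JagKau83}.

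\subsection{Outline of the proof}
For $3\leq d\leq6$ the regular harmonic map $Q:\R^d\to\S^d$ oscillates around the equator with amplitudes $q_0>q_1>\dots$. Close to $Q$ there are stationary solutions $S$ that oscillate in the same way but tend to $-\infty$ at the pole. Because they are unbounded, they can be compared with any solution, whatever its behavior at the pole.
\begin{itemize}
\item Using such functions as barriers, we show in Section \ref{sec:pole} that data whose distance from the equator at the pole exceeds $q_0$ have a locally unique solution, which is instantly smooth.
\item For a shrinker $f$, the function $|\cos f|$ is a strict supersolution of the linearized equation on each of its nodal intervals. This yields the Morse index and, by shooting, the classification. A phase plane comparison then gives the key inequality
\[ |b_n-\hp|>q_n. \]
For $n=0$ this is exactly what unique continuation requires.
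\item Intersections with rescaled copies of $S$ control the number of equator crossings. They exclude the equator map as a blowup limit, and with it type II blowup. A singularity of index $n$ absorbs $n+1$ crossings, and by the key inequality any continuation emits at most $n$. This leads to Theorem \ref{thm:all}.
\item For $n\geq1$ the profile $f_n$ is not monotone. Hence two solutions that blow up with this profile at nearby but different times must intersect, and a totally ordered family contains only countably many of them.
\end{itemize}

\section{Preliminary transformations}\label{sec:pre}

\noindent Eq.~\eqref{eq:u} is invariant under $u\mapsto k\pi\pm u$ and, on $\S^d$, under $r\mapsto\pi-r$. We use these symmetries freely and formulate local statements at $r=0$ only. We write $\mc E:=\frac\pi2+\pi\Z$ for the set of equatorial values. Set $x=\log r$ on $\R^d$ and $x=\log(2\tan\frac r2)$ on $\S^d$. Then $\partial_x=a\partial_r$ and $a\leq r\leq e^x$, and $e^x\leq2r$ if $r\leq1$. Eq.~\eqref{eq:u} turns into
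\begin{equation}\label{eq:x}
a^2u_t=u_{xx}+\gamma u_x-m\sin u\cos u,\qquad\gamma=(d-2)a'(r).
\end{equation}

\subsection{Standard parabolic theory}
If $|u|\leq B$, rescaled interior estimates give
\begin{equation}\label{eq:int}
|\partial_r^j\partial_t^ku(r,t)|\leq C_{j,k,B}\min\{a(r),\sqrt t\}^{-j-2k}.
\end{equation}
Together with local barriers at $t=0$, this yields compactness: a uniformly bounded sequence of solutions whose data converge locally uniformly on $I$ has a subsequence that converges to a solution, locally uniformly on $I\times[0,\infty)$ and locally smoothly for $t>0$. In the same way, any bounded $u_0\in C(I)$ launches a solution. One solves Dirichlet problems on compact intervals that exhaust $I$, with multiples of $\pi$ as barriers, and passes to a limit.

We denote by $z(w;J)$ the number of sign changes of a continuous function $w$ on an interval $J$. It is lower semicontinuous under pointwise convergence. By the intermediate value theorem,
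\begin{equation}\label{eq:sum}
z(\cos w;J)=\sum_{\ell\in\mc E}z(w-\ell;J).
\end{equation}
We use the following three known results.

\smallskip
\noindent\emph{Sturm's theorem} \cite{Mat82,Ang88}. Let $w$ be the difference of two solutions of Eq.~\eqref{eq:u} on $[r_1,r_2]\times[t_1,t_2]$, where $r_1,r_2\in I$, and suppose that $w\neq0$ for $r\in\{r_1,r_2\}$. Then $z(w(\cdot,t);(r_1,r_2))$ is nonincreasing in $t$. For $t>t_1$ the function $w(\cdot,t)$ has finitely many zeros, and for all but countably many $t$ they are simple.

\smallskip
\noindent\emph{Backward uniqueness} \cite{EscSerSve03}. If $w$ is smooth and bounded on $\{X\in\R^d:|X|\geq R\}\times[t_1,t_2]$, $|w_t-\Delta w|\leq C|w|$, and $w(\cdot,t_2)=0$, then $w=0$.

\smallskip
\noindent\emph{Simon's theorem} \cite{Sim83}. If a smooth solution of Eq.~\eqref{eq:U} on $\S^d\times[t_0,\infty)$ converges in $C^\infty$ to a harmonic map along a sequence $t_i\to\infty$, then it does so as $t\to\infty$.

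\subsection{The pendulum equation}
Stationary solutions of Eq.~\eqref{eq:x} satisfy
\begin{equation}\label{eq:pend}
\phi_{xx}+\gamma\phi_x=m\sin\phi\cos\phi .
\end{equation}
So do solutions of Eq.~\eqref{eq:f}, with $x=\log y$ and $\gamma=d-2-\frac12y^2$. In all cases,
\begin{equation}\label{eq:E}
E:=\phi_x^2-m\sin^2\phi\quad\text{satisfies}\quad E_x=-2\gamma\phi_x^2,\qquad E+m=\phi_x^2+m\cos^2\phi .
\end{equation}
Let $\gamma=d-2$. In the $(\phi,\phi_x)$-plane, $(0,0)$ is a saddle with eigenvalues $1$ and $-m$, and $(\frac\pi2,0)$ is a stable focus because $(d-2)^2<4m$. Let $Q$ be the solution with $Q(x)\sim e^x$ as $x\to-\infty$. By \eqref{eq:E} it stays in $(0,\pi)$ and spirals into the focus. Its successive extremal values are $\frac\pi2+(-1)^jq_j$, $j\in\N_0$, where $q_{-1}:=\frac\pi2>q_0>q_1>\dots$. We set
\[ \beta_*:=\hp-q_0\in(0,\hp). \]

\begin{lemma}\label{lem:S}
Let $p\in(q_0,\frac\pi2)$ and let $S$ solve Eq.~\eqref{eq:pend} with $\gamma=d-2$, $S(0)=\frac\pi2+p$, $S'(0)=0$.
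\begin{enumerate}
\item[(i)] We have $S'>0$ on $(-\infty,0)$. Near $-\infty$ we have $E>0$ and $S(x)\leq-ce^{-\gamma x}$ for some $c>0$. This remains true for constants $\gamma$ close to $d-2$.
\item[(ii)] On $[0,\infty)$, $S$ spirals into $\frac\pi2$ with extremal values $\frac\pi2+(-1)^jp_j$, where $p=p_0>p_1>\dots$. For each $j$ we have $p_j\neq q_j$, and $p_j\to q_j$ as $p\to q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the orbit backwards from $x=0$. While $S\in(\frac\pi2,\pi)$ we have $(e^{\gamma x}S')'<0$, so $S$ reaches $\frac\pi2+q_0$ with $S'>0$. From there on the orbit lies above the arc of $Q$ that joins $(0,0)$ to $(\frac\pi2+q_0,0)$. It cannot meet this arc, and it cannot tend to $(0,0)$ because the arc is the unstable manifold of the saddle on this side. Hence $S(x_1)=0$ for some $x_1<0$, with $S'>0$ on $[x_1,0)$. Since $S''(0)<0$, this persists under small changes of $\gamma$. Now $E(x_1)>0$ and $E_x\leq-2\gamma E$, so $S'(x)^2\geq E(x)\geq E(x_1)e^{2\gamma(x_1-x)}$ for $x\leq x_1$. This proves (i). Part (ii) follows from \eqref{eq:E}, continuous dependence, and the fact that $S$ and $Q$ have different orbits.
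\end{proof}

\section{The evolution near a pole}\label{sec:pole}

\noindent In this section $u$ is a solution with arbitrary bounded continuous data on $I$. All arguments are local in time.

\subsection{Singular barriers}
\begin{lemma}\label{lem:trap}
Let $0<\beta<\beta_*$, and let $J=(0,r_0]$ with $r_0\in I$, or $J=I$. Suppose that $u\geq-\beta$ on $J\times\{t_0\}$ and, in the first case, on $\{r_0\}\times[t_0,t_1]$. Then $u\geq-\beta$ on $J\times[t_0,t_1]$. Near the poles, boundedness of $u$ may be replaced by $|u|\leq Ca^{1-d/2}$.
\end{lemma}

\begin{proof}
Take $S$ from Lemma \ref{lem:S}(i) with $p=\frac\pi2-\beta$ and with a damping constant $\gamma_0\in(\frac{d-2}{2},d-2)$ close to $d-2$. Set $\Sigma=S-\pi$ on $(-\infty,0]$ and $\Sigma=-\beta$ on $[0,\infty)$. Then $\Sigma$ is $C^1$, piecewise smooth, nondecreasing, and
\begin{equation}\label{eq:Sigma}
\Sigma''+\gamma_0\Sigma'\geq m\sin\Sigma\cos\Sigma .
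\end{equation}
Choose $r_*\leq1$ and $\eta>0$ such that $\gamma\geq\gamma_0+\eta$ for $r\leq r_*$. For $0<\lambda<r_*$, the function $\Sigma(x-\log\lambda)$ is a stationary subsolution of Eq.~\eqref{eq:x} that equals $-\beta$ for $r\geq\lambda$. If $J=I=(0,\pi)$, we modify it symmetrically near $r=\pi$. It lies below $u$ near the poles since $\gamma_0>\frac d2-1$. The usual comparison principle, applied away from the poles, shows that it lies below $u$ on $J\times[t_0,t_1]$. Now let $\lambda\to0$.
\end{proof}

By symmetry, the same holds for the bounds $u\geq k\pi-\beta$ and $u\leq k\pi+\beta$. In particular, every solution satisfies $|u|\leq\|u(\cdot,0)\|_{L^\infty}+2\pi$, so \eqref{eq:int} holds uniformly in time. Moving the barrier towards the pole removes the assumption at $t=t_0$.

\begin{lemma}\label{lem:clear}
Suppose that $u(r_0,t)\geq-\beta$ for $t\in[t_0,t_1]$ and that either
\begin{enumerate}
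\item[(a)] $0<\beta<\beta_*$ and $|u|\leq B$, or
\item[(b)] $\frac\pi4\leq\beta<\frac\pi2$ and $u\geq-\frac\pi2$ on $(0,r_0]\times[t_0,t_1]$.
\end{enumerate}
If $r_0\leq r_*$, then $u\geq-\beta$ on $(0,r_0]\times[t_0+Cr_0^2,t_1]$. The constants $r_*\in(0,1]$ and $C$ depend on $d,\beta,B$ in case (a), and only on $d$ in case (b).
\end{lemma}

\begin{proof}
In case (a) take $\Sigma,\gamma_0$ as before. In case (b) take $\gamma_0=0$ and $\Sigma(\xi)=-\frac\pi2+(\frac\pi2-\beta)\cos\xi$ on $[-\frac\pi2,0]$, extended affinely to a $C^1$ function on $\R$. Since $m\sin v\cos v\geq v$ for $0\leq v\leq\frac\pi4$, inequality \eqref{eq:Sigma} holds wherever $\Sigma>-\frac\pi2$. In both cases choose $r_*,\eta$ as before and set
\[ \underline u:=\Sigma(x-\log\lambda(t)),\qquad\lambda(t)^2:=K^2r_0^2-2\eta(t-t_0). \]
Here $K$ is so large that $\Sigma(\log\frac2K)\leq-B$ in case (a), and $K=2e^{\pi/2}$ in case (b). Then $\underline u\leq u$ at $t=t_0$, at $r=r_0$, and near the pole. Where $\Sigma'\neq0$ we have $a\leq e^x<\lambda$. Hence, on the set $\{\underline u>u\}$,
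\[ a^2\underline u_t=\eta\frac{a^2}{\lambda^2}\Sigma'\leq(\gamma-\gamma_0)\Sigma'\leq\underline u_{xx}+\gamma\underline u_x-m\sin\underline u\cos\underline u . \]
Thus $\underline u\leq u$ on $(0,r_0]$ as long as $\lambda>0$. In the limit $\lambda\to0$ we obtain the claim at the time $t_0+K^2r_0^2/(2\eta)$. For later times, increase $t_0$.
\end{proof}

\subsection{Solutions in a hemisphere}
For $|v|<\frac\pi2$ let $\Theta(v):=\operatorname{artanh}(\sin v)$, so that $\Theta'=1/\cos$.

\begin{lemma}\label{lem:hemi}
Let $\beta<\frac\pi2$ and $|u|,|v|\leq\beta$ on $(0,r_0]\times[t_0,t_1]$, where $v$ is continuous, and a smooth supersolution of Eq.~\eqref{eq:u} on $\{v<u,\ t>t_0\}$. Let $\mu\geq0$. If $\Theta(u)-\Theta(v)\leq\mu$ holds for $t=t_0$ and for $r=r_0$, then it holds on $(0,r_0]\times[t_0,t_1]$.
\end{lemma}

\begin{proof}
The function $\theta=\Theta(u)$ solves
\[ a^2\theta_t=\theta_{xx}+\gamma\theta_x-(m+\theta_x^2)\tanh\theta, \]
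and $\tilde\theta=\Theta(v)$ is a supersolution where $v<u$. Put $w=\theta-\tilde\theta$ and $\delta=\epsilon e^{-\kappa x}$ with $\kappa>0$. If the claim fails and $\epsilon>0$ is small, then $w-\delta$ has a positive maximum at a point with $0<r<r_0$, $t>t_0$. There we have $\delta<w\leq2\Theta(\beta)$, $w_t\geq0$, $w_x=-\kappa\delta$, $w_{xx}\leq\kappa^2\delta$, and $\tanh\theta-\tanh\tilde\theta\geq\delta\cos^2\beta$. Consequently,
\[ 0\leq a^2w_t\leq\delta\Big[\kappa^2+(d-2)\kappa+2\kappa|\tilde\theta_x|+2\kappa^2\Theta(\beta)-(m+\tilde\theta_x^2)\cos^2\beta\Big]. \]
The bracket is negative if $\kappa$ is small in terms of $\beta$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:reg}
Let $|u|\leq\beta<\frac\pi2$ on $(0,r_0]\times[t_0,t_1]$, $r_0\leq1$. Then $(0,t)$ is regular for $t\in(t_0,t_1)$. With $\lambda=\min\{r_0,\sqrt{t-t_0}\}$ we have
\[ |u(r,t)|\leq C_\beta\frac r\lambda,\qquad|\nabla^jU|\leq C_{\beta,j}\lambda^{-j}\qquad\text{for }r\leq\tfrac12r_0 . \]
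\end{lemma}

\begin{proof}
By increasing $t_0$ and decreasing $t_1$ we may assume $t_1-t_0\leq r_0^2$. Define $W\in(0,\frac\pi2)$ by $\tan W=e^x/(\cos\beta\sqrt{t-t_0})$. Then $W_x=\sin W\cos W$, and $\gamma\leq m-1$ gives
\[ a^2W_t-W_{xx}-\gamma W_x+m\sin W\cos W\geq\sin W\cos W\Big[2\sin^2W-\frac{e^{2x}}{2(t-t_0)}\Big]. \]
Where $W\leq\beta$ we have $\sin^2W\geq e^{2x}/(t-t_0)$, so $W$ is a supersolution there. Moreover, $v=\min\{W,\beta\}$ equals $\beta$ for $t=t_0$ and for $r=r_0$. Lemma \ref{lem:hemi}, applied to $\pm u$, yields $|u|\leq W$ and hence the first bound.

Now regard Eq.~\eqref{eq:u} as a linear equation for $u$ with a potential of size $O(r^{-2})$. Interior estimates at the scale $\min\{r,\lambda\}$ give $|u_r|\leq C/\lambda$, and thus $|\nabla U|\leq C/\lambda$, for $r\leq\frac34r_0$. By a cut-off argument, $U$ solves Eq.~\eqref{eq:U} in the sense of distributions across the pole. Since $|\nabla U|^2U$ is locally bounded, $L^p$ and Schauder estimates finish the proof.
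\end{proof}

\begin{corollary}\label{cor:eps}
Let $0<\beta<\beta_*$ and $|u|\leq B$. There are $r_*,C_0,C_1,\ldots>0$, depending only on $d,\beta,B$, with the following property. If $r_0\leq r_*$ and $|u(r_0,\cdot)-k\pi|\leq\beta$ on $[t-C_0r_0^2,t]\subset[0,\infty)$, then $(0,t)$ is regular, and for $r\leq r_0$ we have $|u(r,t)-k\pi|\leq\beta$ and $|\nabla^jU(\cdot,t)|\leq C_jr_0^{-j}$, $j\geq1$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:clear}(a) gives $|u-k\pi|\leq\beta$ on $(0,r_0]\times[t-r_0^2,t]$. By continuity at $r_0$ and Lemma \ref{lem:trap}, a slightly weaker bound persists for a short time after $t$. Apply Lemma \ref{lem:reg} and \eqref{eq:int}.
\end{proof}

\begin{corollary}\label{cor:open}
If $|u-k\pi|<\frac\pi2$ on $(0,r_1]\times(t_0,t_1)$, then $(0,t)$ is regular for all $t\in(t_0,t_1)$.
\end{corollary}

\begin{proof}
Let $r_*,C$ be the constants of Lemma \ref{lem:clear}(b). Choose $r_0\leq\min\{r_*,r_1\}$ with $[t-(C+1)r_0^2,t+r_0^2]\subset(t_0,t_1)$, and then $\beta\in[\frac\pi4,\frac\pi2)$ such that $|u(r_0,\cdot)-k\pi|\leq\beta$ on this interval. Then $|u-k\pi|\leq\beta$ on $(0,r_0]\times[t-r_0^2,t+r_0^2]$, and Lemma \ref{lem:reg} applies.
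\end{proof}

\subsection{Unconditional uniqueness}
\begin{definition}
A solution is \emph{tame} at $t_0\geq0$ if for each pole there is a $k\in\Z$ such that $\limsup|u(r,t_0)-k\pi|<\beta_*$ as $r$ tends to that pole.
\end{definition}

In this case Lemma \ref{lem:trap} provides $\beta<\beta_*$ and $r_0,\delta>0$ such that
\begin{equation}\label{eq:tame}
|u-k\pi|\leq\beta\quad\text{on }(0,r_0]\times[t_0,t_0+\delta],
\end{equation}
and similarly at the other pole. By Lemma \ref{lem:reg} there are no singular points with $t_0<t<t_0+\delta$. This applies at $t_0=0$ if the data belong to $\mc D$.

\begin{proposition}\label{prop:comp}
Let $u,v$ be solutions, and let $u$ be tame at every $t\in[0,T)$.
\begin{enumerate}
\item[(i)] If $u=v$ at $t=0$, then $u=v$ on $I\times[0,T]$.
\item[(ii)] If $u\leq v$ at $t=0$ and $v$ is tame at every $t\in[0,T)$, then $u\leq v$ on $I\times[0,T]$.
\end{enumerate}
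\end{proposition}

\begin{proof}
By continuity, both statements follow once we show the following: if $u\leq v$ at a time $t_0$ at which both solutions are tame, then $u\leq v$ for a short time afterwards. Choose $\beta,r_0,\delta$ such that \eqref{eq:tame} holds for both solutions at each pole. Let $K\subset K'\subset I$ be the sets of points whose distance from the poles is at least $r_0$ and $\frac12r_0$, respectively, and let $\mu$ be the supremum of $(u-v)_+$ over $K\times[t_0,t_0+\delta]$.

At a given pole, the integers in \eqref{eq:tame} satisfy $k_u\leq k_v$. If $k_u<k_v$, then $u<v$ within distance $r_0$ of it. If $k_u=k_v$, then Lemma \ref{lem:hemi} and $1\leq\Theta'\leq1/\cos\beta$ give $u-v\leq\mu/\cos\beta$ there. Thus $u-v\leq\mu/\cos\beta$ on $I\times[t_0,t_0+\delta]$. On $K'$, the difference $u-v$ solves a linear equation with bounded coefficients. Let $\zeta\geq0$ be smooth with $\zeta=0$ on $K$ and $\zeta=1$ on $\partial K'$. For a large constant $C$, the maximum principle gives
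\[ u-v\leq\frac{\mu}{\cos\beta}e^{C(t-t_0)}\big[\zeta+C(t-t_0)\big]\quad\text{on }K'\times[t_0,t_0+\delta]. \]
Hence $\mu\leq C\delta e^{C\delta}\mu/\cos\beta$, which forces $\mu=0$ if $\delta$ is small.
\end{proof}

\section{The shrinkers}\label{sec:shr}

\subsection{Basic properties}
\begin{lemma}\label{lem:stat}
Let $\phi$ be a bounded solution of Eq.~\eqref{eq:f} on $(0,\infty)$, or a bounded stationary solution of Eq.~\eqref{eq:u} on $I$. Then either $\phi$ is a constant in $\mc E$, or the associated map is smooth at the poles.
\end{lemma}

\begin{proof}
The function $\phi(r/\sqrt{1-t})$, respectively $\phi(r)$, solves Eq.~\eqref{eq:u} for $0\leq t<1$. By \eqref{eq:int}, all $x$-derivatives of $\phi$ are bounded near $x=-\infty$, where $\gamma\to d-2$. By \eqref{eq:E}, $\phi_x$ is square integrable there. Hence $\phi_x,\phi_{xx}\to0$, and $\phi$ tends to a point of $\frac\pi2\Z$. If the limit lies in $\pi\Z$, we apply Lemma \ref{lem:reg}. Otherwise $E+m$ is nonnegative and nonincreasing near $-\infty$, and it tends to $0$ as $x\to-\infty$. Thus it vanishes, and $\phi$ is constant.
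\end{proof}

For a bounded solution $f$ of Eq.~\eqref{eq:f}, the bound \eqref{eq:int} for $\partial_t[f(r/\sqrt{1-t})]$ at $r=1$ also shows
\begin{equation}\label{eq:decay}
|f'(y)|\leq Cy^{-3}\qquad\text{for }y\geq2 .
\end{equation}

For $\alpha\in\R$ let $h_\alpha$ be the smooth solution of Eq.~\eqref{eq:f} on $[0,\infty)$ with $h_\alpha(0)=0$, $h_\alpha'(0)=\alpha$. Existence, uniqueness, and smooth dependence on parameters are standard, since $h_\alpha/y$ solves a radial equation in dimension $d+2$ with a smooth nonlinearity. After rescaling, the same fact shows that $h_\alpha(y/\alpha)\to Q(\log y)$ locally uniformly as $\alpha\to\infty$. By Lemma \ref{lem:stat} and symmetry, classifying the shrinkers amounts to determining
\[ \mc B:=\{\alpha>0:h_\alpha\text{ is bounded}\}. \]
For $\alpha>0$ let $N(\alpha)$ be the number of zeros of $h_\alpha-\frac\pi2$. These are simple. We set $R:=2\sqrt m$.

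\begin{lemma}\label{lem:cone}
Let $\mc Aw+Vw=0$ with $|V|\leq my^{-2}$. If $w(y_1)\geq0$ and $(w/y)'(y_1)>0$ for some $y_1\geq R$, then $w/y$ is strictly increasing on $[y_1,\infty)$. In particular, $w\to\infty$.
\end{lemma}

\begin{proof}
For $y\geq R$ we have $(\mc A+V)y\leq\frac{2m}{y}-\frac y2\leq0$. Therefore $[\rho y^2(w/y)']'=-\rho w\,(\mc A+V)y\geq0$ as long as $w\geq0$.
\end{proof}

The lemma applies to multiples of the difference of any two solutions of Eq.~\eqref{eq:f}. In particular, $h_\alpha-\frac\pi2$ has at most one zero in $[R,\infty)$, and none if $\alpha\in\mc B$.

\begin{lemma}\label{lem:shoot}
If $\alpha\in\mc B$, then $0<h_\alpha<\pi$ on $(0,\infty)$. The set $(0,\infty)\setminus\mc B$ is open, $N$ is locally constant on it, and for $\alpha$ in this set $(-1)^{N(\alpha)+1}h_\alpha(y)\to\infty$ as $y\to\infty$. For small $\alpha>0$ we have $\alpha\notin\mc B$ and $N(\alpha)=1$, and $N(\alpha)\to\infty$ as $\alpha\to\infty$.
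\end{lemma}

\begin{proof}
Suppose that $h_\alpha$ first reaches $\{0,\pi\}$ at $y_1>0$. Then $h_\alpha'(y_1)\neq0$, so $E(y_1)>0$. Since $E$ starts at $0$ and does not increase while $\gamma\geq0$, we have $\gamma<0$ on $[y_1,\infty)$. Hence $y^2h_\alpha'^2\geq E\geq E(y_1)$ there, and $h_\alpha$ tends monotonically to $\pm\infty$. The sign is $+$ exactly if $N(\alpha)$ is odd. A transversal exit persists for nearby $\alpha$, with the same $N$. This proves the first two assertions.

While $0<h_\alpha<\frac\pi2$, the function $\rho h_\alpha'$ is positive and increasing, so $N\geq1$. For small $\alpha$ we have $h_\alpha<\frac\pi2$ on $[0,R]$, and Lemma \ref{lem:cone} gives $N(\alpha)=1$, $\alpha\notin\mc B$. The last assertion follows from the convergence to $Q$.
\end{proof}

\subsection{The linearized operator}
Fix $\alpha_*\in\mc B$, set $f=h_{\alpha_*}$, and let $\zeta_0<\dots<\zeta_n$ be the zeros of $\cos f$, so that $N(\alpha_*)=n+1$. Consider
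\[ \mc L:=\mc A-\frac{m\cos(2f)}{y^2},\qquad\mathfrak q(v):=\int_0^\infty\Big(v'^2+\frac{m\cos(2f)}{y^2}v^2\Big)\rho\,\d y \]
with form domain $\mc H:=\{v:v,v',v/y\in L^2_\rho(0,\infty)\}$. Since $(1-\cos 2f)/y^2$ is bounded, $\mathfrak q$ is closed and bounded below. The space $C^\infty_c(0,\infty)$ is dense in $\mc H$. Moreover, $\mc H$ embeds compactly into $L^2_\rho$, by the corresponding fact for the Gaussian Sobolev space on $\R^d$. Thus, $\mc L$ has discrete spectrum $\lambda_0\geq\lambda_1\geq\dots$.

Direct computation gives the two identities
\begin{equation}\label{eq:ids}
\mc L(yf')=yf',\qquad\mc L\cos f=-P\cos f,\quad P:=f'^2+\frac{m\cos^2f}{y^2}>0 .
\end{equation}
Indeed, the first one follows by differentiating Eq.~\eqref{eq:pend}. For the second, use $\mc A\cos f=-(f'^2+my^{-2}\sin^2f)\cos f$ and $\sin^2f+\cos2f=\cos^2f$. We combine them with Jacobi's identity: if $w$ has no zero in an open interval $J$ and $v\in C^\infty_c(J)$, then
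\begin{equation}\label{eq:jac}
\mathfrak q(v)=\int_Jw^2\big[(v/w)'\big]^2\rho-\int_J\frac{\mc Lw}{w}v^2\rho .
\end{equation}

\begin{proposition}\label{prop:spec}
We have $\lambda_n=1$ and $\lambda_{n+1}<0$. The function $f$ has exactly $n$ critical points, one in each $(\zeta_j,\zeta_{j+1})$. The function $\varphi:=\partial_\alpha h_\alpha|_{\alpha=\alpha_*}$ satisfies $(-1)^{n+1}\varphi(y)/y\to\infty$ as $y\to\infty$.
\end{proposition}

\begin{proof}
Applying \eqref{eq:jac} with $w=\cos f$ on each nodal interval and using density, we find
\begin{equation}\label{eq:pos}
\mathfrak q(v)\geq\int_0^\infty Pv^2\rho>0\quad\text{for all }v\in\mc H\setminus\{0\}\text{ with }v(\zeta_0)=\dots=v(\zeta_n)=0 .
\end{equation}
By the min-max principle, $\lambda_{n+1}<0$. By \eqref{eq:decay}, $\psi=yf'$ belongs to $\mc H$, so it is an eigenfunction with eigenvalue $1$. For each nodal interval $J$ of $\psi$ we have $\mathfrak q(\psi1_J)=-\|\psi1_J\|_{L^2_\rho}^2$. Hence there are at most $n+1$ such intervals, and by Rolle's theorem exactly $n+1$. It follows that $\lambda_n\geq1$, and thus $\lambda_n=1$.

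We have $\mc L\varphi=0$, $\varphi(0)=0$, $\varphi'(0)=1$. In each nodal interval $J$ of $\psi$ there is a zero of $\varphi$, since otherwise \eqref{eq:jac} would give $\mathfrak q(\psi1_J)\geq0$. On the other hand, $\mathfrak q$ vanishes on the restriction of $\varphi$ to the interval between two of its zeros. By \eqref{eq:pos}, $\varphi$ therefore has no zero in $(0,\zeta_0]$ and at most one in each of $(\zeta_0,\zeta_1],\dots,(\zeta_{n-1},\zeta_n],(\zeta_n,\infty)$. Consequently, $\varphi$ has exactly $n+1$ positive zeros, all simple, and the last one, $y_*$, exceeds $\zeta_n$.

On $(y_*,\infty)$ the functions $v=(-1)^{n+1}\varphi$ and $w=|\cos f|$ are positive. By \eqref{eq:ids}, $[\rho w^2(v/w)']'=\rho Pvw>0$, and $(v/w)'(y_*)>0$. Hence $(v/w)'\geq c/\rho$ with $c>0$. Since $f$ is monotone on $(\zeta_n,\infty)$, $w$ is increasing there, and we conclude that $v/y\to\infty$.
\end{proof}

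\subsection{Proof of Theorem \ref{thm:shr}}
Let $\alpha_*\in\mc B$ and $N(\alpha_*)=n+1$. By Proposition \ref{prop:spec}, there is a $y_1>R$ at which $(-1)^{n+1}\varphi/y$ and its derivative are positive. For $\alpha\neq\alpha_*$ close to $\alpha_*$, Lemma \ref{lem:cone} therefore applies to $(-1)^{n+1}(h_\alpha-f)/(\alpha-\alpha_*)$, and this function tends to $\infty$. In particular, $\alpha\notin\mc B$. Furthermore, $h_\alpha-\frac\pi2$ has exactly $n+1$ zeros in $[0,R]$, so $N(\alpha)\in\{n+1,n+2\}$. The parity statement in Lemma \ref{lem:shoot} now gives $N(\alpha)=n+1$ for $\alpha<\alpha_*$ and $N(\alpha)=n+2$ for $\alpha>\alpha_*$.

Thus, $\mc B$ is closed, discrete, and bounded away from $0$. The function $N$ starts at $1$, increases by one immediately after each point of $\mc B$, is otherwise constant, and tends to $\infty$. Hence $\mc B=\{\alpha_0<\alpha_1<\dots\}$ with $N(\alpha_n)=n+1$, and we set $f_n=h_{\alpha_n}$. The remaining assertions are contained in Lemmas \ref{lem:stat}, \ref{lem:shoot}, and Proposition \ref{prop:spec}.\qed

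\subsection{The value at infinity}
\begin{proposition}\label{prop:key}
We have $(-1)^n(b_n-\frac\pi2)>q_n$ for all $n\in\N_0$. In particular, $|b_0-\pi|<\beta_*$.
\end{proposition}

\begin{proof}
Number the intervals of monotonicity of $f_n$ by $j=0,\dots,n$. On the $j$-th one, $(-1)^j(f_n-\frac\pi2)$ increases from $-A_{j-1}$ to $A_j$, where $A_{-1}=\frac\pi2$, all $A_j$ are positive, and $A_n=(-1)^n(b_n-\frac\pi2)$. Let $\sigma(v)$ be its derivative with respect to $x=\log y$ at the point where it takes the value $v$. Likewise, $(-1)^j(Q-\frac\pi2)$ increases from $-q_{j-1}$ to $q_j$ on its $j$-th interval of monotonicity, with derivative $\sigma_Q(v)$.

Assume that $A_{j-1}\geq q_{j-1}$, which is true for $j=0$. On $(-q_{j-1},\min\{A_j,q_j\})$, Eq.~\eqref{eq:pend} yields
\[ \frac{\d}{\d v}(\sigma^2-\sigma_Q^2)=2(d-2)(\sigma_Q-\sigma)+y^2\sigma . \]
The right-hand side is positive wherever $\sigma<\sigma_Q$, and $\sigma_Q$ vanishes at the left endpoint. Hence $\sigma\geq\sigma_Q$ on this interval. Now $\sigma(v)\to0$ as $v\to A_j$, where for $j=n$ we use \eqref{eq:decay}, while $\sigma_Q>0$ on $(-q_{j-1},q_j)$. It follows that $A_j\geq q_j$, and by induction $A_n\geq q_n$.

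If $A_n=q_n$, then $\int_0^{A_n}\d v/\sigma\leq\int_0^{q_n}\d v/\sigma_Q<\infty$ for $j=n$. This is impossible, since the first integral is the length of the $x$-interval $(\log\zeta_n,\infty)$.
\end{proof}

\section{Crossings of the equator}\label{sec:cross}

\noindent From now on $u$ is a solution with data in $\mc D$. A time $t>0$ is called \emph{regular} if there is no singular point at that time. By \eqref{eq:tame}, all small positive times are regular.

\subsection{Intersections with singular stationary solutions}
Let $S$ be as in Lemma \ref{lem:S}, with $\gamma=d-2$. For large $L$, let $S_L$ be the stationary solution of Eq.~\eqref{eq:x} on $I$ with $S_L=S(0)$ and $\partial_xS_L=0$ at $x=-L$. In the variable $x$ we have $S_L(\cdot-L)\to S$ in $C^1_\loc(\R)$ as $L\to\infty$. Since $\gamma>0$ for $r\leq1$, \eqref{eq:E} controls $S_L$ on both sides of the region of convergence. Namely, given $B,\epsilon>0$, there is a $K$ such that for all large $L$,
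\begin{equation}\label{eq:SL}
S_L<-B\ \text{ if }x\leq-K-L,\qquad|S_L-\hp|+|\partial_xS_L|<\epsilon\ \text{ if }x\geq K-L,\ r\leq1 .
\end{equation}
For the first bound note that $E>0$, and hence $\partial_xS_L>0$, persists to the left. For the second, smallness of $E+m$ persists to the right. By continuous dependence, $S_L\to\frac\pi2$ in $C^1_\loc(I)$.

\begin{lemma}\label{lem:inter}
Let $0<t_0<t_1$, $r_1\in I$, and $u(r_1,\cdot)\neq\frac\pi2$ on $[t_0,t_1]$. Suppose that $u(\cdot,t_0)-\frac\pi2$ has $N$ zeros in $(0,r_1)$, all simple, and that $u(r,t_0)\to b\neq\frac\pi2$ as $r\to0$, where $b$ is a regular value of $S$ with $\nu\geq0$ preimages. Then, for all large $L$ and all $t\in[t_0,t_1]$,
\[ z(u(\cdot,t)-S_L;(0,r_1))\leq N+\nu,\qquad z(u(\cdot,t)-\hp;(0,r_1))\leq N+\nu . \]
\end{lemma}

\begin{proof}
Use \eqref{eq:SL} with $B=\sup|u|+1$ and $\epsilon=\frac12|b-\frac\pi2|$. Choose $\delta<\min\{1,r_1\}$ such that $|u(\cdot,t_0)-b|<\epsilon$ on $(0,\delta]$. We count the zeros of $u(\cdot,t_0)-S_L$ for large $L$. There are none for $x\leq-K-L$, and none for $x\geq K-L$, $r\leq\delta$. On $[\delta,r_1]$ there are $N$. By \eqref{eq:int} and interpolation, $u_x(\cdot,t_0)\to0$ as $x\to-\infty$. Hence on $|x+L|\leq K$ the difference is $C^1$-close to $b-S(x+L)$ and has at most $\nu$ zeros.

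For all $t\in[t_0,t_1]$ we have $u\neq S_L$ at $r=r_1$ and for $x\leq-K-L$. Sturm's theorem gives the first bound, and the second follows as $L\to\infty$.
\end{proof}

Note that every $b\in\pi\Z$ is a regular value of $S$ with $\nu\leq1$, and that $\nu=0$ for all $b\geq\pi$.

\begin{lemma}\label{lem:noeq}
For every $T>0$ there is an $r_1\in I$ with $\cos u(r_1,T)\neq0$. If $M=\S^d$, there is no sequence $t_i\to\infty$ along which $u(\cdot,t_i)$ converges pointwise to a constant in $\mc E$.
\end{lemma}

\begin{proof}
By continuity and symmetry, it suffices to exclude the constant $\frac\pi2$. Let $M=\R^d$ and $u(\cdot,T)=\frac\pi2$. The radial function $w=u-\frac\pi2$ satisfies $|w_t-\Delta w|\leq mr^{-2}|w|$. Backward uniqueness outside of arbitrarily small balls gives $u=\frac\pi2$ for $0<t\leq T$, which contradicts $u(\cdot,0)\in\mc D$.

Let $M=\S^d$. The number of zeros of $S_L-\frac\pi2$ in $0<r<\frac\pi2$ tends to $\infty$ with $L$. For large $L$ it is finite, and it is locally constant in $L$ unless there is a zero at $r=\frac\pi2$. Hence there are $L_j\to\infty$ for which the latter happens, and then $S_{L_j}$ is invariant under $(r,u)\mapsto(\pi-r,\pi-u)$. By Sturm's theorem there is an arbitrarily small regular time $t_0$ at which the zeros of $u-\frac\pi2$ are simple; let $N$ be their number. The proof of Lemma \ref{lem:inter}, carried out at both poles, gives $z(u(\cdot,t)-S_{L_j};I)\leq N+2$ for all $t\geq t_0$ and all large $j$. Since $z(\frac\pi2-S_{L_j};I)\to\infty$, the constant $\frac\pi2$ is not a pointwise limit of functions $u(\cdot,t)$ with $t\geq t_0$.
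\end{proof}

\subsection{Emission of crossings}
We call $(0,r_1)\times[t_0,t_1]$ a \emph{window} if $r_1\in I$, $t_0>0$, and $\cos u(r_1,\cdot)\neq0$ on $[t_0,t_1]$. By Lemma \ref{lem:noeq}, for every $T>0$ there is a window with $t_0<T<t_1$. Given a window, we write
\[ Z(t):=z(\cos u(\cdot,t);(0,r_1)). \]
The next statement makes no assumption on the behavior at the pole for $t>t_0$.

\begin{proposition}\label{prop:emit}
Let $(0,r_1)\times[t_0,t_1]$ be a window.
\begin{enumerate}
\item[(i)] If $(0,t_0)$ is regular, then $Z(t)\leq Z(t_0)<\infty$ for all $t\in[t_0,t_1]$.
\item[(ii)] If $\cos u(\cdot,t_0)\neq0$ on $(0,r_1]$ and $u(r,t_0)\to k\pi\pm b_n$ as $r\to0$, then $Z(t)\leq n$ for all $t\in[t_0,t_1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Near $(0,t_0)$ and $(r_1,t_0)$ we have $\cos u\neq0$. By Sturm's theorem and \eqref{eq:sum}, $Z$ is finite and nonincreasing near $t_0$. After increasing $t_0$ slightly, we may assume that the zeros of $\cos u(\cdot,t_0)$ in $(0,r_1)$ are simple. Fix $\ell\in\mc E$. By symmetry we may assume $\ell=\frac\pi2$ and $b:=u(0,t_0)\geq\pi$. Lemma \ref{lem:inter} applies with $\nu=0$, and summation over $\ell$ gives the claim.

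(ii) We may assume that the limit is $b_n\in[0,\pi]$. For $\ell\in\mc E\setminus\{\frac\pi2\}$ we have $|b_n-\ell|\geq\frac\pi2$, so the same argument shows that $u(\cdot,t)-\ell$ has no sign change. It remains to consider $\ell=\frac\pi2$. By Proposition \ref{prop:key} and Lemma \ref{lem:S}(ii), we can choose $p$ so close to $q_0$ that $p_n<|b_n-\frac\pi2|$ and $p_j\neq|b_n-\frac\pi2|$ for $j<n$. Then $b_n$ is a regular value of $S$. Number the intervals of monotonicity of $S$ by $j=0,1,\dots$. On those with $j\geq n$ we have
\[ (-1)^n(S-\hp)\leq p_n<(-1)^n(b_n-\hp). \]
Hence $b_n$ has at most $n$ preimages, and Lemma \ref{lem:inter} applies with $N=0$ and $\nu\leq n$.
\end{proof}

\section{The evolution of arbitrary data}\label{sec:all}

\subsection{Self-similarity of blowup}
\begin{proposition}\label{prop:blow}
Suppose that $(0,T)$ is singular and that $(0,t)$ is regular for all $t<T$ close to $T$. Then the conclusion of Theorem \ref{thm:all}(ii) holds.
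\end{proposition}

\begin{proof}
\emph{Step 1: convergence away from the pole.} We use the monotonicity formula of Struwe \cite{Str88} in similarity coordinates. Let $\chi$ be a smooth cut-off with $\chi(r)=1$ for $r\leq\frac12$ and $\chi(r)=0$ for $r\geq1$. By \eqref{eq:int}, $\frac{a'}{a}-\frac1r=O(r)$, and $a^{-2}-r^{-2}=O(1)$, the function $\chi u$ solves the Euclidean version of Eq.~\eqref{eq:u} up to a bounded error for $t$ near $T$. Hence $w(y,s):=(\chi u)(ye^{-s/2},T-e^{-s})$ satisfies
\[ w_s=\mc Aw-\frac{m}{y^2}\sin w\cos w+O(e^{-s}) \]
uniformly in $y$. For large $s$, $w$ is smooth up to $y=0$, and integration by parts gives
\[ \frac{\d}{\d s}\int_0^\infty\Big(w_y^2+\frac{m\sin^2w}{y^2}\Big)\rho\,\d y\leq-\int_0^\infty w_s^2\rho\,\d y+Ce^{-2s}. \]
Thus $w_s^2\rho$ is integrable in $(y,s)$. By \eqref{eq:int}, all derivatives of $w$ are bounded for $y$ in compact subsets of $(0,\infty)$, so $w_s\to0$ locally uniformly. The $\omega$-limit set of $w$ in $C^\infty_\loc(0,\infty)$ is therefore nonempty, compact, and connected, and it consists of bounded solutions of Eq.~\eqref{eq:f}. By Theorem \ref{thm:shr} it is countable. Hence it is a single point $F$.

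\emph{Step 2: $F$ is not a constant in $\mc E$.} Otherwise we may assume $F=\frac\pi2$. Choose a window $(0,r_1)\times[t_0,T]$ such that $(0,t_0)$ is regular and the zeros of $u(\cdot,t_0)-\frac\pi2$ in $(0,r_1)$ are simple. By Lemma \ref{lem:inter}, $z(u(\cdot,t)-S_L;(0,r_1))$ is bounded uniformly for $t\in[t_0,T]$ and large $L$. But at $t=T-e^{-2L}$ and $r=ye^{-L}$ we have
\[ u-S_L\to\hp-S(\log y)\qquad\text{as }L\to\infty, \]
and the limit changes sign infinitely often. This is a contradiction.

\emph{Step 3: convergence at the pole.} By Lemma \ref{lem:stat}, $F(0)=k\pi$ for some $k\in\Z$. Fix $\beta\in(0,\beta_*)$ and $y_0>0$ with $|F-k\pi|<\beta$ on $[0,y_0]$, and put $r_0=y_0\sqrt{T-t}$. For $t'\in[t-C_0r_0^2,t]$, the quotient $r_0/\sqrt{T-t'}$ stays in a fixed compact subset of $(0,y_0]$. By Step 1, Corollary \ref{cor:eps} applies for all $t<T$ close to $T$. It bounds all $y$-derivatives of $w$ on $[0,y_0]$, and \eqref{eq:conv} follows. Together with \eqref{eq:int}, this also gives the type I bound.

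\emph{Step 4: uniformity.} Let $Y\geq2$. In the region $r\leq Y\sqrt{T-t}$, \eqref{eq:unif} follows from \eqref{eq:conv}. If $r>Y\sqrt{T-t}$, then $t':=T-r^2/Y^2<t\leq T$, and \eqref{eq:int} gives $|u(r,t)-u(r,t')|\leq CY^{-2}$. Moreover, $u(r,t')\to F(Y)$ as $r\to0$, and $|F(y)-F(Y)|\leq CY^{-2}$ for $y\geq Y$ by \eqref{eq:decay}. Letting $Y\to\infty$ proves \eqref{eq:unif}.

If $F=k\pi$, then $(0,T)$ is regular by \eqref{eq:unif} and Corollary \ref{cor:eps}. Hence $F=k\pi\pm f_n$ for some $n$.
\end{proof}

\begin{corollary}\label{cor:drop}
Let $(0,T)$ be as in Proposition \ref{prop:blow}, with index $n$, and consider a window with $t_0<T<t_1$. If $t<T<t'$ are close to $T$, then $Z(t)\geq n+1$ and $Z(t')\leq Z(t)-1$.
\end{corollary}

\begin{proof}
Since $\cos b_n\neq0$, there is an $r_2<r_1$ with $\cos u(\cdot,T)\neq0$ on $(0,r_2]$. For times near $T$, the number of sign changes of $\cos u$ on $(r_2,r_1)$ is nonincreasing by Sturm's theorem. On $(0,r_2)$ it is at least $n+1$ at time $t$ by \eqref{eq:conv}, and at most $n$ at time $t'$ by Proposition \ref{prop:emit}(ii).
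\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}
Existence was shown in Section \ref{sec:pre}. Let $T>0$ be the supremum of all times up to which there are finitely many singular points at $r=0$, and suppose $T<\infty$. Choose a window with $t_0<T<t_1$ and $(0,t_0)$ regular. By Proposition \ref{prop:emit}(i), $Z$ is bounded on $[t_0,t_1]$. Let $\mc R$ be the open set of $t\in(t_0,t_1)$ for which $(0,t)$ is regular.

We claim that $\mc R$ is dense. In a given open subinterval of $(t_0,t_1)$, pick a time $t_*$ at which $Z$ is maximal. Choose $Z(t_*)+1$ points of $(0,r_1)$ at which $\cos u(\cdot,t_*)$ is nonzero with alternating signs, and let $r_0$ be the smallest of them. These signs persist for $t$ near $t_*$. By maximality, $\cos u(\cdot,t)$ does not change sign on $(0,r_0]$ for such $t$. Hence $|u-k\pi|\leq\frac\pi2$ there for a fixed $k$, and the inequality is strict by the strong maximum principle. Corollary \ref{cor:open} shows that $t_*\in\mc R$.

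Let $\tau_1<\dots<\tau_N<t_1$ be right endpoints of components of $\mc R$. Corollary \ref{cor:drop} applies at each $\tau_i$. By density we find $s_i,s_i'\in\mc R$ with $s_i<\tau_i<s_i'<s_{i+1}$ and $Z(s_i')\leq Z(s_i)-1$. Proposition \ref{prop:emit}(i) gives $Z(s_1)\leq Z(t_0)$ and $Z(s_{i+1})\leq Z(s_i')$, so $N\leq Z(t_0)$. Thus, $\mc R$ is dense and has finitely many components, which means that $(t_0,t_1)\setminus\mc R$ is finite. This contradicts the definition of $T$ and proves (i). Now Proposition \ref{prop:blow} applies to every singular point and gives (ii).

Let $M=\S^d$. Near any time $T>0$ we can split $I$ into two windows, one for each pole. By Proposition \ref{prop:emit}(i) and Corollary \ref{cor:drop}, $z(\cos u(\cdot,t);I)$ is finite and nonincreasing on the set of regular times, and it drops by at least one for each singular point. For small $t$ it is at most $z(\cos u_0;I)$, by \eqref{eq:tame} and Sturm's theorem. This proves the bound in (iii).

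After the last singular time, the energy identity shows that $|\partial_tU|^2$ is integrable in space and time. By \eqref{eq:int}, $u_t\to0$ locally uniformly on $I$, and $u(\cdot,t_i)$ converges locally to a bounded stationary solution $\phi$ for some $t_i\to\infty$. By Lemmas \ref{lem:noeq} and \ref{lem:stat}, $\phi$ defines a smooth harmonic map. For a small fixed $r_0$ and all large $i$, Corollary \ref{cor:eps} applies at time $t_i$ at both poles. Hence $U(\cdot,t_i)$ converges in $C^\infty(\S^d)$, and Simon's theorem completes the proof.\qed

\subsection{Weak solutions}\label{sec:weak}
Let $M=\S^d$ and let the initial map be smooth. By the proof of Proposition \ref{prop:comp}, any solution agrees with the classical one for a short time. By \eqref{eq:int} and dominated convergence, its energy is continuous in $t$. Since there are only finitely many singular times, the energy identity holds for all $t$. Thus, $U$ is a weak solution of Eq.~\eqref{eq:U} with $\nabla U\in L^\infty_tL^2$ and $\partial_tU\in L^2_tL^2$.

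Conversely, let $U=(\omega A(r,t),B(r,t))$ be a weak solution with the same data that has this integrability on bounded time intervals. As there is only one space variable, $(A,B)$ is continuous on $I\times[0,\infty)$, so $(A,B)=(\sin u,\cos u)$ with $u$ continuous. Testing with multiples of $(\omega\cos u,-\sin u)$ shows that $u$ solves Eq.~\eqref{eq:u} weakly, and hence classically, on $I\times(0,\infty)$. The energy bound and the Cauchy--Schwarz inequality give $|u|\leq Ca^{1-d/2}$ on bounded time intervals. By Lemma \ref{lem:trap}, $u$ is bounded. Hence it is a solution in the sense of Definition \ref{def:sol}.

\section{The evolution of generic data}\label{sec:gen}

\subsection{Continuation through the ground state}
Let $T^*\in(0,\infty]$ be the first time at which $u$ has a singular point of positive index. By \eqref{eq:unif} and Proposition \ref{prop:key}, $u$ is tame at every $t<T^*$. Proposition \ref{prop:comp} shows that any solution with the same data agrees with $u$ up to time $T^*$. By Theorem \ref{thm:all}(ii), the presence and the index of a singular point are determined by the solution at earlier times. Hence $T^*=T^*(u_0)$ depends only on the data. Moreover, solutions with ordered data remain ordered up to the smaller of their two times $T^*$.

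\begin{lemma}\label{lem:exp}
There is a function $g$ as in Theorem \ref{thm:gen}(iii) such that the asymptotics stated there hold at every singular point of index $0$.
\end{lemma}

\begin{proof}
Consider a solution on $\R^d$ with constant data $b_0$, and let $|b_0-\pi|<\beta<\beta_*$. By Lemma \ref{lem:trap}, it stays within distance $\beta$ of $\pi$. It is therefore tame at all times, unique by Proposition \ref{prop:comp}, and regular by Lemma \ref{lem:reg}. Uniqueness implies scale invariance, so it has the form $g(r/\sqrt t)$ with $g$ smooth, $g(0)=\pi$, and $g(\infty)=b_0$.

Let $(0,T)$ be a singular point of $u$ of index $0$. We may assume $F=f_0$. The functions $u^\lambda(r,t):=u(\lambda r,T+\lambda^2t)$ solve Eq.~\eqref{eq:u} with $a(\lambda r)/\lambda$ in place of $a(r)$. As $\lambda\to0$, this coefficient tends to $r$ and the data tend to $b_0$, locally uniformly. By compactness and uniqueness, $u^\lambda\to g(r/\sqrt t)$ locally uniformly on $(0,\infty)\times[0,\infty)$. Lemmas \ref{lem:trap} and \ref{lem:reg} give $|u^\lambda-\pi|\leq Cr/\sqrt t$ for $r,t\leq1$ and small $\lambda$. Hence the convergence is uniform on $\{r^2+t=1,\ r>0,\ t>0\}$, which is the claim.
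\end{proof}

\subsection{Stability through singularities}
\begin{proposition}\label{prop:stab}
Let $u_0\in\mc D$ and let $T_1<T^*(u_0)$ be a regular time. Let $u^j$ be solutions whose data $u_0^j$ converge to $u_0$ in $\mc D$. Then $T^*(u_0^j)>T_1$ for large $j$. The singular points of $u^j$ with $t\leq T_1$ correspond bijectively to those of $u$ and converge to them. If $M=\S^d$, then $u^j(\cdot,T_1)\to u(\cdot,T_1)$ uniformly.
\end{proposition}

\begin{proof}
The $u^j$ are uniformly bounded. By compactness and uniqueness, $u^j\to u$ locally uniformly on $I\times[0,T^*(u_0))$, and locally smoothly for $t>0$. Lemmas \ref{lem:trap} and \ref{lem:reg} give a $\delta>0$ such that $u^j$ has no singular points with $t<\delta$ for large $j$. If $(0,t)$, $t\leq T_1$, is regular for $u$, then Corollary \ref{cor:eps} with a small fixed $r_0$ applies to $u^j$ at all times near $t$. Thus, on a fixed neighborhood of $(0,t)$ and for large $j$, the maps $U^j$ are smooth with uniform bounds, and $u^j$ has the same value at the pole as $u$. This proves the last assertion. It remains to study arbitrarily short time intervals around the finitely many singular points of $u$.

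Let $(0,T)$ be one of them, say with $F=f_0$. Fix $Y$ with $f_0(Y)>\frac\pi2$. For $t_0<T$ close to $T$ set $r_1=Y\sqrt{T-t_0}$. By \eqref{eq:conv}, $\cos u(\cdot,t_0)$ has exactly one zero in $(0,r_1]$, and it is simple. By \eqref{eq:unif} and the monotonicity of $f_0$, we have $\cos u(r_1,\cdot)<0$ on $[t_0,T]$, and hence on $[t_0,t_1]$ for $t_1>T$ close to $T$. For large $j$, $(0,r_1)\times[t_0,t_1]$ is therefore a window for $u^j$ with $Z(t_0)=1$. By Proposition \ref{prop:emit}(i) and Corollary \ref{cor:drop}, $u^j$ has at most one singular point $(0,t)$ with $t_0<t<t_1$, and its index is $0$. There is at least one, because $u^j(0,t_0)=0$ and $u^j(0,t_1)=\pi$ by Lemma \ref{lem:exp}.
\end{proof}

\subsection{Ordered families of data}
The next lemma prevents two ordered solutions from converging to the same unstable state.

\begin{lemma}\label{lem:grow}
Let $J$ be a compact interval, let $\varrho>0$ and $V$ be smooth on $J$, and suppose that $\int_J(\chi'^2+V\chi^2)\varrho<0$ for some smooth $\chi$ supported in the interior of $J$. Then there is an $\epsilon>0$ such that no equation
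\[ w_s=\varrho^{-1}(\varrho w')'+bw'-(V+c)w,\qquad|b|,|c|\leq\epsilon, \]
has a smooth, positive, bounded solution on $J\times[s_0,\infty)$.
\end{lemma}

\begin{proof}
With $\xi=w'/w$, integration by parts and completion of the square give
\begin{align*}
\frac{\d}{\d s}\int_J\chi^2\log w\,\varrho&=\int_J\big[\chi^2\xi^2-(2\chi'-b\chi)\chi\xi-(V+c)\chi^2\big]\varrho\\
&\geq-\int_J\big[(\chi'-\tfrac12b\chi)^2+(V+c)\chi^2\big]\varrho .
\end{align*}
For small $\epsilon$ this is bounded below by a positive constant, so $w$ is unbounded.
\end{proof}

\begin{proposition}\label{prop:chain}
If $\mc C\subset\mc D$ is totally ordered, then $\mc C\setminus\mc G$ is at most countable.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:comp} and the strong maximum principle, solutions with different data in $\mc C$ are strictly ordered on $I$ for all $t>0$ that precede both of their times $T^*$.

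\emph{Data with $T^*<\infty$.} If $F=k\pi\pm f_n$ with $n\geq1$, then $F'$ takes both signs. For each such $F$ we can therefore fix $y_1,y_2,\epsilon>0$ and $\vartheta>1$ with
\begin{equation}\label{eq:cross}
F(\vartheta y_1)-F(y_1)>2\epsilon,\qquad F(\vartheta y_2)-F(y_2)<-2\epsilon .
\end{equation}
For each $u_0\in\mc C$ with $T:=T^*(u_0)<\infty$ we select a singular point of positive index at time $T$. We label $u_0$ by the pole, the profile $F$, and a rational $\tau\in(0,T)$ such that
\[ |u(y\sqrt{T-t},t)-F(y)|<\epsilon\quad\text{for }0<T-t\leq\tau,\quad y\in\{y_1,y_2,\vartheta y_1,\vartheta y_2\}, \]
where $r$ is measured from the selected pole. There are countably many labels. Let $u,v$ come from different data with the same label, and let $T_u\leq T_v$ be their times $T^*$. It suffices to show that $T_v-T_u>\tau(1-\vartheta^{-2})$.

Suppose that $0<T_v-T_u\leq\tau(1-\vartheta^{-2})$. Define $t<T_u$ by $T_v-t=\vartheta^2(T_u-t)$. Then $T_v-t\leq\tau$. At $r=y_i\sqrt{T_v-t}=\vartheta y_i\sqrt{T_u-t}$, the difference $u-v$ is within $2\epsilon$ of $F(\vartheta y_i)-F(y_i)$. By \eqref{eq:cross} it takes both signs, which contradicts the ordering.

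Suppose that $T_u=T_v$. In similarity coordinates both solutions converge to $F$. On any compact $J\subset(0,\infty)$, the positive function $w=|u-v|$ then solves an equation as in Lemma \ref{lem:grow}, with $\varrho=\rho$, $V=my^{-2}\cos(2F)$, and $b,c\to0$ as $s\to\infty$. Since $\mathfrak q(yF')<0$ and $C^\infty_c(0,\infty)$ is dense in $\mc H$, the lemma applies for a suitable $J$. This contradicts the boundedness of $w$.

\emph{Data with $T^*=\infty$.} On $\R^d$ these belong to $\mc G$, so let $M=\S^d$. By Theorem \ref{thm:all}(iii), each of the corresponding solutions converges uniformly to a smooth stationary solution $\phi$. Suppose that $\phi$ is not constant. Differentiating Eq.~\eqref{eq:pend} shows that $\psi=a\phi_r$ satisfies
\[ a^{-m}(a^m\psi')'-V\psi=(d-2)\psi,\qquad V=ma^{-2}\cos(2\phi). \]
As $\psi$ vanishes at the poles, a cut-off of $\psi$ satisfies the hypothesis of Lemma \ref{lem:grow} with $\varrho=a^m$. Applying the lemma to the difference of two solutions, we obtain a neighborhood of $\phi$ in $C([0,\pi])$ that does not contain the limit of any other element of $\mc C$ with $T^*=\infty$. Thus, the nonconstant limits are pairwise distinct and form a discrete subset of a separable metric space. Hence there are at most countably many.
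\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}
For $u_0\in\mc G$ we have $T^*(u_0)=\infty$, so (ii) follows from Proposition \ref{prop:comp}. Part (iii) is Lemma \ref{lem:exp}. The last assertion of (i) is Proposition \ref{prop:chain}. Applied to $\{u_0+\sigma\chi:\sigma\in\R\}$ with $0\leq\chi\in C^\infty_c(I)\setminus\{0\}$, it shows that $\mc G$ is dense.

By Proposition \ref{prop:stab}, the sets $\{T^*>j\}$, $j\in\N$, are open. If $M=\R^d$, their intersection is $\mc G$. Finally, let $M=\S^d$ and $u_0\in\mc G$. Fix $\beta\in(0,\beta_*)$ and a regular time $T_1$ with $|u(\cdot,T_1)-k\pi|\leq\frac12\beta$ for some $k\in\Z$. By Proposition \ref{prop:stab}, any solution $v$ with data close to $u_0$ has $T^*>T_1$ and $|v(\cdot,T_1)-k\pi|\leq\beta$. By Lemmas \ref{lem:trap} and \ref{lem:reg}, this bound persists and there are no further singular points. The limit of the flow is then a harmonic map $\Phi$ whose last component $\Phi_{d+1}$ has no zero. Integrating $\Delta\Phi_{d+1}=-|\nabla\Phi|^2\Phi_{d+1}$ over $\S^d$ shows that $\Phi$ is constant. Hence $\mc G$ is open.\qed

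\end{document}
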